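# On the Bloch–Kato conjecture for Rankin–Selberg products and residually reducible automorphy lifting over CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r_1,r_2$ be $l$-adic Galois representations of a CM field, of arbitrary dimensions, such that $r_1\oplus r_2$ is ordinary with distinct Hodge–Tate weights and has large residual image. No self-duality is assumed. We prove the rank part of the Bloch–Kato conjecture for $r_1\otimes r_2^\vee$ when it is non-critical of positive weight, and in many critical cases. This includes Jannsen's vanishing conjecture for such representations. The proof rests on an automorphy lifting theorem over CM fields for residually reducible representations, which also gives a new potential automorphy theorem.

## 1 Introduction

Let $F$ be a CM field (imaginary or totally real), let $l$ be a prime, and fix $\iota:\overline{\mathbb Q}_l\cong\mathbb C$. For an algebraic $l$-adic representation $V$ of $G_F$, the Bloch–Kato conjecture [BK], [FPR] predicts
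$$\operatorname{ord}_{s=0}L(V,s)=\dim H^1_f(F,V^\vee(1))-\dim H^0(F,V^\vee(1)).$$
Suppose that $V$ has positive weight. Granting the functional equation, the conjectures for $V$ and for $V^\vee(1)$ both amount to $H^1_f(F,V)=0$. When all Hodge–Tate weights of $V$ are positive, this is essentially Jannsen's conjecture [Ja].

For Tate twists of Artin representations the vanishing is due to Soulé [So]. For modular forms, Kato's Euler system [Ka] gives it for all Tate twists outside an unspecified finite set. Results in higher rank, such as [LTXZZ], mostly concern conjugate self-dual representations. For a cohomological cuspidal representation $\pi$ of $\mathrm{GL}_n(\mathbb A_F)$ with no self-duality, the case known to us is the weight zero representation $r_\iota(\pi)\otimes r_\iota(\pi)^\vee$. It was treated by patching in [A'C], [Ma, §4.2] and [AHTW2].

In this paper we use patching to treat $r_1\otimes r_2^\vee$ for two unrelated representations of different weights.

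### 1.1 Main theorems

We say that $r$ has *motivic weight* $w\in\mathbb Z$ if $\mathrm{HT}_{\tau c}(r)=\{w-h: h\in \mathrm{HT}_\tau(r)\}$ for all $\tau$. Every $r_\iota(\pi)$ has a motivic weight. The word "ordinary" always includes Hodge–Tate regularity.

**Theorem 1.1.** *Let $r_1,r_2$ be algebraic $l$-adic representations of $G_F$ of dimensions $n_1,n_2$ and motivic weights $w_1,w_2$. Put $n=n_1+n_2$, $w=w_1-w_2$ and $V=r_1\otimes r_2^\vee$. Assume the following.*

1. *$l\ge 4n+2$, and $r_1\oplus r_2$ is ordinary at every $v\mid l$.*
2. *The pair $(\bar r_1,\bar r_2)$ is enormous (Definition 2.1), and $\bar r_1\oplus\bar r_2$ is fully decomposed generic.*
3. *One of the following holds.*
   - *(a) Some Hodge–Tate weight $h$ of $V$ satisfies $0<h<w$.*
   - *(b) $l$ splits completely in $F$ and the pair is strongly enormous. Moreover, there are $\tau$, $h\in\mathrm{HT}_\tau(V)$ and $k\in\mathbb Z$ with $0<h+k<w$, such that $k$ is not a difference of two elements of $\mathrm{HT}_\tau(r_1\oplus r_2)$, nor of two elements of $\mathrm{HT}_{\tau c}(r_1\oplus r_2)$.*

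*Then $H^1_f(F,V)=0$.*

**Remark 1.2.**

1. Suppose that $r_1$ and $r_2$ are ordinary. Their sum is ordinary if all Hodge–Tate weights of $V$ are positive, or if they are all nonzero and $l$ splits completely in $F$. Examples of enormous pairs are given in §6.2.
2. If $F$ is imaginary and $w>0$, condition (a) says exactly that $V$ is not critical. Condition (b) allows critical $V$. An integer $k$ as in (b) exists if $w\ge2$ and the Hodge–Tate weights are in general position, and it always exists if $w\ge 2n^2$.
3. The theorem says nothing about $w\le1$, and in particular nothing about central values.

**Theorem 1.3.** *Let $F$ be imaginary, and let $\pi_i$ be cohomological cuspidal representations of $\mathrm{GL}_{n_i}(\mathbb A_F)$ such that $r_i=r_\iota(\pi_i)$ satisfy the conditions of Theorem 1.1. Let $L(V,s)$ be the corresponding shift of the Rankin–Selberg $L$-function of $\pi_1\times\pi_2^\vee$.*

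1. *We have $\operatorname{ord}_{s=0}L(V,s)=\dim H^1_f(F,V^\vee(1))$ and $\operatorname{ord}_{s=0}L(V^\vee(1),s)=\dim H^1_f(F,V)$.*
2. *If all Hodge–Tate weights of $V$ are positive, then $H^2(G_{F,S},V^\vee(1))=0$ for every finite set $S$ containing the $l$-adic and the ramified places.*

The potential automorphy theorems [Qi, Theorem 1.4] and [Ma, §5.3] assume residual irreducibility. We obtain a residually reducible counterpart.

**Theorem 1.4.** *Let $l\ge2n+2$, and let $r:G_F\to\mathrm{GL}_n(\overline{\mathbb Q}_l)$ be irreducible, algebraic, and ordinary at every $v\mid l$. Suppose that $\bar r=\bar r_1\oplus\bar r_2$ is fully decomposed generic and that $(\bar r_1,\bar r_2)$ is enormous. Then there is a CM Galois extension $L/\mathbb Q$, linearly disjoint from any given number field, such that $r|_{G_{FL}}$ is attached to a cohomological cuspidal representation of $\mathrm{GL}_n(\mathbb A_{FL})$.*

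### 1.2 New ideas in this paper

We show that $H^1_f(F,V)$ and $H^1_f(F,V^\vee)$ cannot both be nonzero. Under condition (a), the second group is nonzero by an Euler characteristic formula.

A class in each group gives a homomorphism $x$ from $G_F$ to the units of the fibre at $y=0$ of the order
$$\begin{pmatrix}*&*\\ y*&*\end{pmatrix}\subset \mathrm M_n(\mathcal O[y]).$$
We deform $x$ inside this order and treat $y$ as a variable. The argument has three parts.

**Taylor–Wiles primes.** For $\bar r_1\oplus\bar r_2$, these primes cannot kill the off-diagonal part of the dual Selmer group. For the reduction of $x$ they can, because its image spans the fibre of the order. The patched deformation ring then has a component through $x$ on which $y\neq0$ generically, so its generic representation is irreducible.

**Automorphy of this component.** A Dwork motive with a suitable structure of level $l^2$ gives an automorphic point with $y=l$. After inverting $y$, Taylor's Ihara avoidance [Ta] carries automorphy to the component through $x$.

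**The range of degrees.** This component has codimension $l_0=n[F^+:\mathbb Q]-1$ over the patched weight space. Hence the eigensystem of $r_1\oplus r_2$ occurs in the cohomology of $\mathrm{GL}_n$ in two degrees at least $l_0$ apart. But this eigensystem is Eisenstein, and Franke's theorem confines it to an interval of length $l_0-1$.

**Comparison with earlier work.** The residually reducible lifting theorems of [SW] and [ANT] concern polarized representations, and they require the reducible locus to be small. Here the reducible locus has larger dimension than the irreducible one. We use the patching method of [CG] and [ACC+], in the form recalled in [Ma, §4], and we patch pseudodeformation rings through a free group as in [NT]. Section 3 adapts [ACC+, §5] to interior cohomology, following [Sc] and [AHTW1]. Case (b) uses Harris's tensor product trick [Ha].

### 1.3 Organization of this paper

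Section 2 contains the deformation theory. Section 3 proves the local-global compatibility that we need at Eisenstein maximal ideals. Section 4 proves the lifting theorem and Section 5 proves Theorem 1.4. Section 6 proves Theorems 1.1 and 1.3.

### 1.4 Notation

We follow the conventions of [Ma, §1.4]. Frobenius elements are geometric, and the cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$. A representation is *algebraic* if it is unramified almost everywhere and de Rham above $l$. We put $d=[F^+:\mathbb Q]$ and $l_0=nd-1$, and we write $S_l$ for the set of $l$-adic places. The field $E/\mathbb Q_l$ is finite and is enlarged when necessary. It has ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$.

A representation of $G_{F_v}$, $v\mid l$, is *ordinary* of dominant weight $\lambda$ if it has a stable full flag whose $i$-th graded character sends $\mathrm{Art}(a)$ to $\prod_\tau\tau(a)^{-\lambda_{\tau,n-i+1}-i+1}$ for all $a$ near $1$.

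A residual representation is *fully decomposed generic* if there is a prime $p\neq l$, split completely in $F$, such that at each $v\mid p$ it is unramified with Frobenius eigenvalues satisfying $\alpha_i/\alpha_j\ne p$ for all $i,j$. There are then infinitely many such $p$. The property is preserved on replacing $F$ by $FL$, if $L/\mathbb Q$ is a CM Galois extension linearly disjoint from a suitable fixed number field [Ma, Lemma 5.10]. All our base changes are of this form, and are chosen to preserve the image of the residual data together with $\bar\varepsilon$.

## 2 Deformations with values in an order

Propositions 2.3, 2.6 and 2.8 are the main results of this section. Let $F$ be imaginary and $l\ge2n+2$. Fix $\bar r_i:G_F\to\mathrm{GL}_{n_i}(\mathbb F)$ and put
$$\bar\rho=\bar r_1\oplus\bar r_2,\qquad H=\bar\rho(G_{F(\zeta_l)}),\qquad \mathfrak l=\mathrm M_{n_1}(\mathbb F)\times\mathrm M_{n_2}(\mathbb F),$$
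$$\mathfrak n^+=\mathrm{Hom}(\bar r_2,\bar r_1),\qquad \mathfrak n^-=\mathrm{Hom}(\bar r_1,\bar r_2).$$

### 2.1 Taylor–Wiles primes

**Definition 2.1.** The pair $(\bar r_1,\bar r_2)$ is *enormous* if the following hold.

- (i) The algebras $\mathbb F[h]$, for $h\in H$ with $n$ distinct eigenvalues, span $\mathfrak l$.
- (ii) $\mathfrak n^+$ and $\mathfrak n^-$ have no common Jordan–Hölder factor as $\mathbb F[G_F]$-modules.
- (iii) $\mathfrak n^+\oplus\mathfrak n^-$ and $\operatorname{ad}\bar\rho(1)$ have no common Jordan–Hölder factor as $\mathbb F_l[G_F]$-modules.

It is *strongly enormous* if, in addition, (i) holds using only those $h$ for which $h^2$ has $n$ distinct eigenvalues.

From now on the pair is enormous. By (i), $\bar r_1$ and $\bar r_2$ are absolutely irreducible and non-isomorphic on $G_{F(\zeta_l)}$. By (iii), $\zeta_l\notin F$. Hence $\mathfrak n^\pm$ and $\operatorname{ad}\bar\rho(1)$ have no $G_F$-invariants.

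For an $\mathcal O[y]$-algebra $A$, let $\mathfrak I(A)$ be the module of block matrices $(X_{ij})_{1\le i,j\le2}$ of shape $(n_1,n_2)$. Multiply them as usual, except that the terms $X_{12}X'_{21}$ and $X_{21}X'_{12}$ are multiplied by $y$. Put $\mathcal G(A)=\mathfrak I(A)^\times$. The map
$$(X_{ij})\mapsto\begin{pmatrix}X_{11}&X_{12}\\ yX_{21}&X_{22}\end{pmatrix}$$
is a ring homomorphism to $\mathrm M_n(A)$, and is an isomorphism if $y\in A^\times$. For a homomorphism $x$ into $\mathcal G(A)$, we write $\rho_x$ for the resulting representation.

If $y=0$ in $A$, then $x$ consists of two representations $r_1,r_2$ and two cocycles, with values in $\mathrm{Hom}(r_2,r_1)$ and $\mathrm{Hom}(r_1,r_2)$. Fix $\bar x:G_F\to\mathcal G(\mathbb F)$, with $y=0$ and diagonal part $\bar\rho$. We assume that $\bar x$ is *non-split*, meaning that both cohomology classes are nonzero. Let $G_F$ act on $\mathfrak g=\mathfrak I(\mathbb F)$ by conjugation. Let $S\supset S_l$ be a finite set outside which $\bar x$ is unramified, and put $q=\dim H^1(G_{F,S},\mathfrak g^\vee(1))$.

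**Lemma 2.2.** *Let $m\ge1$. Call $\sigma\in G_{F(\zeta_{l^m})}$ regular if $\bar\rho(\sigma)$ has $n$ distinct eigenvalues.*

1. *The algebras $\mathbb F[\bar x(\sigma)]$, for regular $\sigma$, span $\mathfrak g$.*
2. *There is a set $Q_m$ of $q$ places outside $S$, of degree one over $\mathbb Q$ and with regular Frobenius elements, such that $H^1(G_{F,S},\mathfrak g^\vee(1))$ injects into $\bigoplus_{v\in Q_m}H^1(F_v,\mathfrak g^\vee(1))$.*

*Proof.* By [Gu], a faithful representation of dimension at most $l-2$ of a finite group with no nontrivial normal $l$-subgroup is semisimple. So $H^1(H,\operatorname{ad}\bar\rho)=0$. In particular $H$ has no quotient of order $l$, and $\bar\rho(G_{F(\zeta_{l^m})})=H$.

Let $L$ and $L'$ be obtained by adjoining $\zeta_{l^m}$ to the splitting fields of $\bar\rho$ and $\bar x$. The group $\mathrm{Gal}(L/F)$ is a central extension, by a cyclic $l$-group, of a group containing $H$ with index prime to $l$. Inflation-restriction gives
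$$H^1(L/F,\mathfrak n^\pm)=H^1(L/F,\operatorname{ad}\bar\rho(1))=0.$$
We identify $U=\mathrm{Gal}(L'/L)$ with an $\mathbb F_l[G_F]$-submodule of $\mathfrak n^+\oplus\mathfrak n^-$.

(1) Both projections of $U$ are nonzero, since $\bar x$ is non-split. By (ii), the $\mathbb F$-span of $U$ is $U^+\oplus U^-$ with $0\ne U^\pm\subset\mathfrak n^\pm$. Let $\mathfrak s$ be the span in the statement. It surjects onto $\mathfrak l$ by (i), and it is stable under conjugation by $1+U$. Hence
$$\mathfrak s\supset[U^+\oplus U^-,\mathfrak l]\supset \mathrm M_{n_1}(\mathbb F)U^++\mathrm M_{n_2}(\mathbb F)U^-.$$
The common kernel of the elements of $U^+$ is a proper subrepresentation of $\bar r_2$, so it is zero. Thus $\mathrm M_{n_1}(\mathbb F)U^+=\mathfrak n^+$. The same holds for $\mathfrak n^-$, and $\mathfrak s=\mathfrak g$.

(2) By (iii), $H^1(L'/F,\operatorname{ad}\bar\rho(1))=0$. The module $\mathfrak g^\vee$ has a filtration with associated graded $\operatorname{ad}\bar\rho$, so $H^1(L'/F,\mathfrak g^\vee(1))=0$. Given a nonzero class $\kappa$, there is therefore $\sigma'\in G_{L'}$ with $\kappa(\sigma')\neq0$.

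By (1), the functional $\kappa(\sigma')$ is nonzero on $\mathbb F[\bar x(\sigma)]\subset\mathfrak g^\sigma$ for some regular $\sigma$. Then one of $\kappa(\sigma)$ and $\kappa(\sigma'\sigma)$ lies outside $(\sigma-1)\mathfrak g^\vee$. Chebotarev's theorem gives a suitable place at which $\kappa$ is nonzero. We repeat this $q$ times. ∎

Liftings of $\bar x$ are taken over complete Noetherian local $\mathcal O[[y]]$-algebras with residue field $\mathbb F$. By Nakayama's lemma, the image of a lifting to $A$ spans $\mathfrak I(A)$. In particular, $\rho_x$ is absolutely irreducible if $A=\mathcal O$ and $y\ne0$.

Let $\mathcal R_m$ and $\mathcal R_v$ be the universal lifting rings for $G_{F,S\cup Q_m}$ and $G_{F_v}$. Adjoin to $\mathcal R_m$ a matrix of variables $Z_v$ for each $v\in S$. Conjugating the universal lifting by $1+Z_v$ and restricting to $G_{F_v}$ makes $\mathcal R_m[[Z]]$ an algebra over $\mathcal R^{\rm loc}=\widehat\bigotimes_{v\in S}\mathcal R_v$, where the product is over $\mathcal O[[y]]$.

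**Proposition 2.3.** *The $\mathcal R^{\rm loc}$-algebra $\mathcal R_m[[Z]]$ is topologically generated by $g=nq+n^2-dn^2$ elements.*

*Proof.* The relative tangent space consists of the cocycles $G_{F,S\cup Q_m}\to\mathfrak g$ equipped with a trivialization at each $v\in S$. Its dimension is
$$n^2-h^0(F,\mathfrak g)+\sum_{v\in S}h^0(F_v,\mathfrak g)+\dim\ker\Big(H^1(G_{F,S\cup Q_m},\mathfrak g)\to\bigoplus_{v\in S}H^1(F_v,\mathfrak g)\Big).$$
The Selmer group dual to this kernel vanishes by Lemma 2.2, and $h^0(F,\mathfrak g^\vee(1))=0$. For $v\in Q_m$ we have $h^1(F_v,\mathfrak g)-h^0(F_v,\mathfrak g)=n$. By the Greenberg–Wiles formula, the displayed number equals $g$. ∎

### 2.2 Irreducible components of local lifting rings

Assume now that $S=S_l\sqcup R\sqcup\{u\}$ and that the following holds.

**(L)** The maps $\bar x$ and $\bar\varepsilon$ are trivial on $G_{F_v}$ for $v\in S_l\cup R$. We have $[F_v:\mathbb Q_l]>1+n(n+1)/2$ for $v\mid l$, and $H^2(F_u,\operatorname{ad}\bar\rho)=0$.

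Let $\Lambda$ and $\widetilde\Lambda$ be the completed group algebras over $\mathcal O$ of the maximal torsion-free pro-$l$ quotients of $\prod_{v\mid l}(\mathcal O_{F_v}^\times)^n$ and $\prod_{v\mid l}(F_v^\times)^n$. Let $\chi_{v,i}:G_{F_v}\to\widetilde\Lambda^\times$ be $\varepsilon^{1-i}$ times the $i$-th tautological character.

Let $\xi=(\xi_{v,i})$ be a family of characters $\mathbb F_v^\times\to1+\varpi\mathcal O$, for $v\in R$ and $1\le i\le n$, viewed as characters of inertia. We use two families: $\xi=1$, and a family $\xi=\xi_0$ whose members at each $v$ are pairwise distinct. Consider the conditions
$$\operatorname{tr}\rho(\sigma)=\sum_i\chi_{v,i}(\sigma),\qquad \prod_{i=1}^n\big(\rho(\sigma_i)-\chi_{v,i}(\sigma_i)\big)=0\qquad(v\mid l,\ \sigma,\sigma_i\in G_{F_v}),\tag{2.1}$$
$$\operatorname{tr}\rho(\sigma)=\sum_i\xi_{v,i}(\sigma)\qquad(v\in R,\ \sigma\in I_{F_v}).\tag{2.2}$$
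Since $l>n$, the trace conditions determine the characteristic polynomials. Let $A^\xi$ be the $\widetilde\Lambda$-algebra classifying $\mathrm{GL}_n$-valued liftings $(\rho_v)_{v\in S_l\cup R}$ of the trivial representations that satisfy (2.1) and (2.2).

**Proposition 2.4** ([ACC+, Proposition 6.2.12 and Lemma 6.2.26]). *Put $a=1+n^2(|S|-1)+dn(n+1)$.*

1. *Each irreducible component of $\operatorname{Spec}A^\xi$ either has dimension $a$ and characteristic zero, or has dimension at most $a-2$. The second kind does not pass through any point at which, for each $v\mid l$, the $\chi_{v,i}$ are distinct on inertia.*
2. *Each component of $\operatorname{Spec}A^1/\varpi$ of dimension $a-1$ lies in a unique component of $\operatorname{Spec}A^1$.*
3. *$\operatorname{Spec}A^{\xi_0}$ has exactly one component of dimension $a$.*

The reference uses the subring obtained by omitting the Frobenius values of the $\chi_{v,i}$. Our ring is finite over that one, and these values are determined by $\rho_v$ wherever the $\chi_{v,i}$ are distinct on inertia. So the statements carry over.

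**Lemma 2.5.** *Let $A$ be a complete Noetherian local ring, let $f_1,\dots,f_k\in\mathfrak m_A$, and put $A'=A[[y,U_1,\dots,U_k]]/(yU_i-f_i)$. Then $A'[1/y]$ is flat over $A$. If $A$ is a domain, then the quotient of $A'$ by its $y$-power torsion is a domain of dimension $\dim A+1$.*

*Proof.* The ring $A'$ is a completion of $A[y,U]/(yU_i-f_i)$, which becomes $A[y^{\pm1}]$ on inverting $y$. This gives flatness.

Let $I=(f_1,\dots,f_k)$. The quotient in question is the completion of the extended Rees algebra $A[y,I/y]$ at its homogeneous maximal ideal. It has dimension $\dim A+1$, and it consists of the series $\sum_{j\in\mathbb Z}a_jy^j$ with $a_j\in A$ and $a_{-j}\in I^j$ for $j>0$.

Choose a discrete valuation $\nu$ on $A$ centred at $\mathfrak m_A$. For a nonzero series, $\nu(a_j)\to\infty$ as $j\to-\infty$, so there is a least $j$ at which $\nu(a_j)$ is minimal. If $j,j'$ are these indices for two series, then the coefficient of $y^{j+j'}$ in their product is nonzero. ∎

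Put $\mathcal B=(\mathcal R^{\rm loc}\widehat\otimes_{\mathcal O}\widetilde\Lambda)[[X_1,\dots,X_g]]$. Let $\mathcal A^\xi$ be the quotient of $\mathcal B[1/y]$ on which the local representations satisfy (2.1) and (2.2). By the dimension of a component of $\operatorname{Spec}\mathcal A^\xi$ we mean that of its closure in $\operatorname{Spec}\mathcal B$.

**Proposition 2.6.** *Every component of $\operatorname{Spec}\mathcal A^\xi$ has dimension at most $2+dn+nq+n^2(|S|+1)$. Call it main if equality holds.*

*Main components have characteristic zero, and $\mathcal A^{\xi_0}$ has exactly one, say $\eta_0$. For each main component $\eta$ of $\mathcal A^1$, there is a prime $\bar\eta$ of $\mathcal A^1/\varpi=\mathcal A^{\xi_0}/\varpi$ at which $\mathcal A^1$ and $\mathcal A^{\xi_0}$ are one-dimensional, with unique minimal primes $\eta$ and $\eta_0$ respectively.*

*Proof.* By (L), $\mathcal R_u$ is a power series ring in $n^2$ variables over $\mathcal O[[y]]$. Choose topological generators of the maximal pro-$l$ quotient of $G_{F_v}$ for each $v\in S_l\cup R$. Let the $f_i\in A^\xi$ be the entries of the lower left blocks of their images.

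The equations saying that $x$ is a homomorphism agree with those for $\rho_x$ up to factors of $y$. Hence $\mathcal A^\xi=A'[1/y]$, where $A$ is the power series ring over $A^\xi$ in $g+n^2$ variables. By Lemma 2.5, the map $A^\xi\to\mathcal A^\xi$ is faithfully flat. It carries each prime to a prime and raises its dimension by $g+n^2+1$. Now apply Proposition 2.4. ∎

**Definition 2.7.** A lifting $x:G_F\to\mathcal G(\mathcal O)$ of $\bar x$, with $y\in\varpi\mathcal O$, is *admissible* if it is unramified almost everywhere and one of the following holds.

- $y\neq0$, and $\rho_x$ is ordinary at all $v\mid l$.
- $y=0$, the representation $\rho_x^{\rm ss}=r_1\oplus r_2$ is ordinary at all $v\mid l$, and both cocycles have classes in $H^1_f$.

It is *normalized* if, in addition, it is unramified outside $S_l\cup R$, and $\rho_x^{\rm ss}$ is unipotently ramified at $R$ and semistable at $S_l$, with graded characters congruent to $1$ modulo $l$.

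The graded characters of a normalized lifting define a map $\widetilde\Lambda\to\mathcal O$.

**Proposition 2.8.** *Let $x$ be admissible and normalized. Any point $\mathcal B\to\mathcal O$ given by the $x|_{G_{F_v}}$ and these characters lies in the closure of a main component of $\operatorname{Spec}\mathcal A^1$.*

*Proof.* If $y\ne0$, this follows from Proposition 2.4(1) and the proof of Proposition 2.6.

Let $y=0$ and $\rho=r_1\oplus r_2$. The sum of the two cocycles defines a deformation of $\rho$ to $E[t]/t^2$ with class in $H^1_f(F,\operatorname{ad}\rho)$. We claim that for each $v\in S$ its restriction to $G_{F_v}$ extends to a representation $\rho_t$ over $E[[t]]$, continuous modulo each $t^k$, which satisfies (2.1) if $v\mid l$ and (2.2) with $\xi=1$ if $v\in R$.

Suppose that $v\nmid l$. After a conjugation, the deformation leaves inertia unchanged and multiplies the image of a Frobenius lift by $1+tX$, where $X$ commutes with $\rho(I_{F_v})$. The same formula defines $\rho_t$.

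Suppose that $v\mid l$, and let $(D,\varphi,N,\mathrm{Fil})=D_{\rm st}(\rho)$. Since the class lies in $H^1_f$, the deformation corresponds to
$$\big(D\otimes_E E[t]/t^2,\ (1+tX)\varphi,\ N,\ (1+tY)\mathrm{Fil}\big)$$
with $XN=NX$. The same formulas define a filtered $(\varphi,N)$-module $D_k$ over $E[t]/t^k$. It is an iterated extension of $D$, hence admissible.

Because $\rho$ is ordinary, $D$ has $n$ distinct slopes. The sum of the $i$ lowest slope subspaces of $D_k$ is stable under $\varphi$ and $N$, and is free of rank $i$. Its Newton number is the least possible Hodge number of a submodule of its size, so it is admissible. The resulting $\rho_t$ therefore has a stable full flag lifting that of $\rho$. This proves the claim.

The off-diagonal blocks of $\rho_t$ are divisible by $t$. Dividing each of them by $t$ gives a homomorphism $G_{F_v}\to\mathcal G(E[[t]])$ with $y=t^2$, which reduces to $x$ at $t=0$. So our point lifts to a map $\mathcal B\to E[[t]]$ that induces $\mathcal A^1\to E((t))$. Any component through this last point is main, by Proposition 2.4(1). ∎

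## 3 Local-global compatibility at Eisenstein maximal ideals

Proposition 3.1 is the main result of this section. We use the locally symmetric spaces $X_K$, the local systems $\mathcal V_\lambda$, the Hecke polynomials $P_v(X)$, the groups $\mathrm{Iw}_v(b,c)$ and the ordinary parts of [Ma, §4.1.2] and [ACC+, §5.2]. The action of $T_n(F_l)=\prod_{v\mid l}(F_v^\times)^n$ on ordinary parts is normalized so that weight independence is equivariant.

### 3.1 Torsion coefficients

Assume that $d>1$, that $\bar\rho$ is fully decomposed generic, and that $\bar\rho$ and $\bar\varepsilon$ are trivial on $G_{F_v}$ for $v\mid l$. Let $\Sigma\supsetneq S_l$ be a finite set outside which $\bar\rho$ is unramified. Assume that every prime lying below $\Sigma$ or ramified in $F$ splits in an imaginary quadratic subfield of $F$.

Let $K_v$ be $\mathrm{Iw}_v(b,b)$ for $v\mid l$, $\mathrm{Iw}_v(1,1)$ for $v\in\Sigma\setminus S_l$, and $\mathrm{GL}_n(\mathcal O_{F_v})$ otherwise. Put $\mathbb T=\mathbb T^\Sigma[T_n(F_l)]$. Let $\mathfrak m$ be the maximal ideal given by $\bar\rho$ and the trivial character of $T_n(F_l)$. Define the $\chi_{v,i}$ from $T_n(F_l)$ as in §2.2.

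Given an $n$-dimensional determinant [Ch] with trace $\operatorname{tr}$, we define two ideals. The ideal $J$ is generated by the Gram determinants $\det(\operatorname{tr}(\sigma_i\sigma_j))_{1\le i,j\le n^2}$ with $\sigma_i\in G_F$. The ideal $\mathfrak o$ is generated by the elements
$$\operatorname{tr}(\sigma)-\sum_i\chi_{v,i}(\sigma),\qquad \operatorname{tr}\Big(\gamma\prod_{i=1}^n\big(\sigma_i-\chi_{v,i}(\sigma_i)\big)\Big),\tag{3.1}$$
where $v\mid l$, $\sigma,\sigma_i\in G_{F_v}$ and $\gamma\in G_F$.

**Proposition 3.1.** *Let $T$ be the algebra of endomorphisms of $H^*(X_K,\mathcal O/\varpi^m)^{\rm ord}_{\mathfrak m}$ generated by $\mathbb T$ and the diamond operators at $\Sigma\setminus S_l$. There are an ideal $I\subset T$ with $I^\delta=0$, where $\delta$ depends only on $n$ and $d$, and a continuous determinant $D$ of $G_{F,\Sigma}$ over $T/I$, with the following properties.*

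1. *For $v\notin\Sigma$, $\mathrm{Frob}_v$ has characteristic polynomial $P_v(X)$.*
2. *For $v\in\Sigma\setminus S_l$, each $\sigma\in I_{F_v}$ has characteristic polynomial $\prod_i(X-\langle\sigma\rangle_i)$, where $\langle\sigma\rangle_i$ is the $i$-th diamond operator of $\mathrm{Art}^{-1}(\sigma)$.*
3. *$J\mathfrak o=0$.*

*Proof.* Parts 1 and 2 are a special case of [He, Theorem 1.6]. That theorem identifies the restriction of $D$ to a place $v\nmid l$ with the action of the integral Bernstein centre, for every maximal ideal.

For part 3, let $\mathcal P$ be the completed tensor product of the universal pseudodeformation ring of $\bar\rho$ with the completed group algebra of the pro-$l$ completion of $T_n(F_l)$. The natural map $\mathbb T\to\mathcal P$ has dense image.

Let $\mathfrak a\subset\mathcal P$ be an ideal. Say that a finite $\mathbb T$-module has *type $\mathfrak a$* if it is killed by a bounded power of the preimage of some open ideal containing $\mathfrak a$. Here "bounded" means bounded in terms of $n$ and $d$. For a module finitely generated over $\mathcal O$, we ask this of all its finite subquotients. The property passes to subquotients, to extensions of bounded length, and through Hochschild–Serre spectral sequences. By [He], all the localized cohomology groups of $X_K$ below have type $0$. We must prove that they have type $J\mathfrak o$.

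*Step 1: a twist.* By the Grunwald–Wang theorem, choose a character $\psi$ of $G_F$, of finite order prime to $l$, with two properties:

- $\psi\psi^c$ is nontrivial on $G_{F_v}$ for each $v\mid l$;
- $\bar\rho\bar\psi\oplus(\bar\rho\bar\psi)^{c,\vee}\bar\varepsilon^{1-2n}$ is decomposed generic.

By Hochschild–Serre and Chebotarev's theorem, we may enlarge $\Sigma$ and shrink $K$ away from $l$. So assume that $K^l$ is a small principal congruence subgroup, of level a rational integer, on which $\psi\circ\det$ is trivial.

*Step 2: a weight.* Let $\widetilde G$ be the quasi-split unitary group in $2n$ variables, $P$ its Siegel parabolic, and $\tilde\rho$ the half sum of its positive roots. Choose one place of $F$ above each $l$-adic place of $F^+$, and let $\tau$ run over the embeddings inducing these places. Identify a weight $\lambda$ of $\mathrm{GL}_n$ with the weight
$$(-\lambda_{\tau c,n},\dots,-\lambda_{\tau c,1},\lambda_{\tau,1},\dots,\lambda_{\tau,n})_\tau$$
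of $\widetilde G$.

Start from $\lambda_{\tau,i}=-4iM$ and $\lambda_{\tau c,i}=-4niM$. Fix $\tau_1\neq\tau_2$. Perturb the $2n$ coordinates at $\tau_1$ by integers that are pairwise more than $4n$ apart and small compared with $M$. Do this so that $\sum_i(\lambda_{\tau,i}+\lambda_{\tau c,i})$ remains independent of $\tau$. If $M$ and the perturbations are sufficiently divisible, weight independence lets us replace $\mathcal O/\varpi^m$ by $\mathcal V_\lambda/\varpi^m$. So it is enough to treat $H^*(X_K,\mathcal V_\lambda)^{\rm ord}_{\mathfrak m}$.

Let $\lambda(a)$ be obtained by adding $a$ to every $\lambda_{\tau,i}$ and $\lambda_{\tau c,i}$. This changes the cohomology only by a Tate twist. The $n^2$ integers $i+ni'$ with $1\le i,i'\le n$ are distinct. So for each $0\le j\le n^2$ there is an odd multiple $a$ of $M$ with
$$\lambda(a)=\omega(\tilde\lambda+\tilde\rho)-\tilde\rho.$$
Here $\tilde\lambda$ is dominant, and $\omega$ is the same shuffle, of length $n^2-j$, at every $\tau$.

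No difference of two distinct coordinates of $\tilde\lambda+\tilde\rho$ at $\tau_1$ equals such a difference at $\tau_2$. By Clozel's purity lemma, a cuspidal representation of a proper Levi subgroup contributing to the cohomology would give such an equality. Hence the rational cohomology of $\widetilde G$ in weight $\tilde\lambda$ is cuspidal, by [FS].

*Step 3: the boundary cohomology has type $J$.* Filter the Borel–Serre boundary of $X_K$ by its strata. Apply the Leray, Hochschild–Serre and Künneth spectral sequences, as in the proof of [Sc, Theorem 5.4.1]. This gives a filtration of bounded length. On each graded piece, $\mathbb T^\Sigma$ acts through the Hecke algebra of a proper Levi subgroup, and the determinant is a product of determinants of smaller dimension.

After localizing at $\mathfrak m$, the factors lift $\bar r_1$ and $\bar r_2$, so they come from representations. The group algebra then acts through an algebra of rank less than $n^2$, and all the Gram determinants vanish.

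It remains to prove that the interior cohomology $H^*_!=H^*_!(X_K,\mathcal V_\lambda)^{\rm ord}_{\mathfrak m}$ has type $\mathfrak o$.

*Step 4: reduction to degrees divisible by $d$.* The group $F^\times\cap K$ acts trivially on $\mathcal V_\lambda$. So the centre gives an action of a compact torus of dimension $d-1$ on $(X_K,\mathcal V_\lambda)$. Since $\det K\subset K$ and $l\nmid n$, the determinant restricts on its orbits to isogenies of degree prime to $l$.

Consider cup product with the degree one classes pulled back by the determinant, and contraction with the circles in the torus. These operators commute with $\mathbb T$ and generate a split Clifford algebra. Therefore $H_!^*\cong H_0^*\otimes\bigwedge^*\mathcal O^{d-1}$ for a graded $\mathbb T$-module $H_0^*$. Each $H_0^i$ is thus a summand of some $H_!^{dj}$.

*Step 5: degree shifting.* Fix $j$, and take $a,\omega,\tilde\lambda$ as in Step 2. Let $\pi_c$, $\pi$ and $\tilde\pi$ be the complexes of smooth representations computing, at infinite level at $l$ and modulo $\varpi^k$, the compactly supported cohomology of $X$, the cohomology of $X$, and the cohomology of the boundary $\partial\widetilde X$ for $\widetilde G$.

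The Siegel stratum is open in $\partial\widetilde X$. It fibres over spaces for $\mathrm{GL}_n$ in compact nilmanifolds, which become acyclic at infinite level. As in the proof of [ACC+, Theorem 5.4.1], it follows that the natural map $\mathrm{Ind}_P^{\widetilde G}\pi_c\to\mathrm{Ind}_P^{\widetilde G}\pi$ factors through $\tilde\pi$.

Take ordinary cohomology in weight $\tilde\lambda$, level $b$ and degree $dn^2$. By the local results [ACC+, Propositions 5.3.4 and 5.3.8], the two outer terms have compatible Bruhat filtrations. On one graded piece, the map between them is
$$H_c^{dj}(X_K,\mathcal V_{\lambda(a)}/\varpi^k)^{\rm ord}\to H^{dj}(X_K,\mathcal V_{\lambda(a)}/\varpi^k)^{\rm ord}.$$
Pass to the limit over $k$. We find that $H^{dj}_!$, twisted by $\psi\varepsilon^{-a}$, is a subquotient of $H^{dn^2}(\partial\widetilde X,\mathcal V_{\tilde\lambda})^{\rm ord}$ localized at a decomposed generic maximal ideal.

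By [CS] and [Ko, Theorem 1.3], the localization of $H^{dn^2}(\widetilde X,\mathcal V_{\tilde\lambda})^{\rm ord}$ is torsion-free and surjects onto this boundary cohomology. By Step 2 it is cuspidal. So its Hecke algebra is reduced, and the associated Galois representations are ordinary. Thus the $2n$-dimensional analogues of the elements (3.1) vanish in this algebra.

Now take a subquotient of the twisted $H_!^{dj}$ on which $\mathcal P$ acts. The Satake transform is computed in the proof of [ACC+, Proposition 5.4.13], and that computation does not involve the maximal ideal. It sends the $2n$-dimensional trace to $\operatorname{tr}_1+\operatorname{tr}_2$, where $\operatorname{tr}_1$ is the trace of $D\otimes\psi\varepsilon^{-a}$ and $\operatorname{tr}_2=\operatorname{tr}_1^{c,\vee}\varepsilon^{1-2n}$. It sends the ordered list of $2n$ characters at $v$ to a shuffle of the ordered lists for the two summands.

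Choose $\sigma_0\in G_{F_v}$, of pro-order prime to $l$, such that $\alpha=\psi(\sigma_0)$ and $\beta=\psi^c(\sigma_0)^{-1}$ are distinct. By residual triviality, $\sigma_0$ lies in the kernels of $D$, $D^c$, $\varepsilon$ and the untwisted characters. So $e=(\sigma_0-\beta)/(\alpha-\beta)$ acts as $1$ on the first summand and its characters, and as $0$ on the second summand and its characters.

The identities extend linearly to the group algebra. Substitute $\sigma e$ in the first one. In the second, substitute $e$ for each of the $n$ variables belonging to the second summand. The results are the identities (3.1) for a twist of $D$, hence for $D$. So $H_!^{dj}$ has type $\mathfrak o$. ∎

### 3.2 Characteristic zero

**Lemma 3.2.** *Let $F$ be imaginary. Let $\rho$ be a semisimple representation whose Hecke eigensystem occurs in $H^*(X_K,\mathcal V_\lambda)\otimes\overline{\mathbb Q}_l$, for some level $K$.*

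1. *If $\rho$ is irreducible, then it is attached to a cuspidal representation, and the degrees in which it occurs differ by at most $l_0$.*
2. *Suppose that $\rho=r_1\oplus r_2$, where the $r_i$ are irreducible and algebraic with motivic weights $w_1\ne w_2$, and $r_1\not\cong r_2\otimes\varepsilon^{\pm1}$. Then the degrees in which it occurs differ by at most $l_0-1$.*

*Proof.* By [Fr] and [FS], the cohomology is a direct sum over cuspidal supports. By the Jacquet–Shalika theorem, only one support has the given eigensystem. If this support has $k$ blocks, then $\rho$ is a sum of $k$ representations attached to the blocks; see the proof of [ACC+, Theorem 2.4.10]. The cuspidal cohomology of $\mathrm{GL}_m$ lies in an interval of length $md-1$. This proves (1).

For (2), suppose first that $k=1$. By the Jacquet–Shalika bound there is an integer $w_0$ such that the Frobenius eigenvalues at an unramified place satisfy
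$$q_v^{(w_0-1)/2}<|\iota\alpha|<q_v^{(w_0+1)/2}.$$
The algebraic character $\det r_i$ is pure of weight $n_iw_i$. Hence $w_1=w_0=w_2$, a contradiction.

So $k=2$. Write the support as $(Q,\sigma_1\otimes\sigma_2)$, with exponent in the closed positive chamber. Since $r_1\not\cong r_2\otimes\varepsilon^{\pm1}$, it is not the support of a residual representation [MW]. Also $\sigma_1\not\cong\sigma_2$. Therefore Franke's filtration [Fr, Theorem 14] has a single step. The space of automorphic forms with this support is
$$\mathrm{Ind}_Q^{\mathrm{GL}_n}(\sigma_1\otimes\sigma_2\otimes\mathbb C[\mathfrak a]),$$
where $\mathfrak a$ is the one-dimensional split centre of the Levi subgroup modulo that of $\mathrm{GL}_n$.

We compute its cohomology by Kostant's theorem [BW, III.3]. Only one Kostant representative gives the required infinitesimal character, and $H^*(\mathfrak a,\mathbb C[\mathfrak a])=\mathbb C$ lies in degree zero. So, up to one shift, the degrees are those of the tensor product of the cuspidal cohomologies of the two blocks. They lie in an interval of length $(n_1d-1)+(n_2d-1)=l_0-1$. ∎

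## 4 Automorphy lifting

**Theorem 4.1.** *Let $F$ be imaginary and $l\ge2n+2$. Assume the following.*

1. *$(\bar r_1,\bar r_2)$ is enormous, $\bar\rho$ is fully decomposed generic, and $\bar x$ is non-split.*
2. *There is an admissible lifting $z$ of $\bar x$, with $y\neq0$, such that $\rho_z\cong r_\iota(\Pi)$ for an $\iota$-ordinary cohomological cuspidal representation $\Pi$.*

*Let $x$ be any admissible lifting of $\bar x$, and let $\lambda$ be the weight of $\rho_x^{\rm ss}$. Then, after replacing $F$ by $FL$ for a solvable CM extension $L/\mathbb Q$ linearly disjoint from any given number field, the eigensystem of $\rho_x^{\rm ss}$ occurs in $H^*(X_K,\mathcal V_\lambda)[1/l]$, for some $K$, in two degrees that differ by at least $l_0$.*

*Proof.* By the base change arguments of [Ma, §4.1.3], we may assume the following.

- Condition (L) holds, with $u$ above a fully decomposed generic prime, and $d>1$.
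- The liftings $x$ and $z$ are normalized.
- $\Pi$ has Iwahori fixed vectors at $S_l\cup R$ and is unramified elsewhere.
- Every prime below $S$ or ramified in $F$ splits in an imaginary quadratic subfield of $F$.

The representation $\Pi$ remains cuspidal because $\rho_z$ remains irreducible. Let $K_v$ be $\mathrm{Iw}_v(1,1)$ for $v\in S_l\cup\{u\}$, the Iwahori subgroup for $v\in R$, and $\mathrm{GL}_n(\mathcal O_{F_v})$ otherwise.

*Step 1: complexes at finite level.* Choose $Q_m$ by Lemma 2.2. Put $\Delta=\mathbb Z_l^{nq}$ and $S_\infty=\Lambda[[\Delta]]$. This is a regular local ring, and
$$\dim S_\infty-l_0=2+dn+nq.\tag{4.1}$$
Choose a generator of $\mathbb F_v^\times$ for each $v\in Q_m$. This identifies $\Delta/l^m$ with a group of diamond operators at $Q_m$. Let $S_m$ be the finite quotient of $S_\infty$ by $\varpi^m$ and the elements $\gamma^{l^m}-1$, for all group elements $\gamma$.

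The construction of [ACC+, §§6.5–6.6] gives minimal complexes $C_m^\xi$ of finite free $S_m$-modules. They compute the dual of the ordinary cohomology of the corresponding cover, with coefficients $\mathcal O/\varpi^m(\xi^{-1})$. This cohomology is localized at $\mathfrak m$ and at an ordering of the Frobenius eigenvalues at each $v\in Q_m$.

There are Hecke-equivariant isomorphisms $C^1_m/\varpi\cong C_m^{\xi_0}/\varpi$. The $\Delta$-coinvariants of $C_m^1$ are the reduction of a fixed perfect complex $C$ over $\Lambda$. The fibre of $C$ at a dominant weight $\mu$ is dual to $R\Gamma(X_K,\mathcal V_\mu)^{\rm ord}_{\mathfrak m}$. These facts use only Hida theory, the structure of the Iwahori Hecke algebra at $Q_m$, and the existence of $\bar\rho$. They do not use that $\bar\rho$ is irreducible.

Let $\mathcal P_m$ be the pseudodeformation ring of $\bar\rho$ on $G_{F,S\cup Q_m}$, taken over $\widetilde\Lambda$, and put $Q_0=\emptyset$. Let $T_m^\xi$ be the algebra of endomorphisms of $C_m^\xi$, in the homotopy category, generated by $\mathbb T$ and $\Delta$.

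The kernel of the action of $T_m^\xi$ on cohomology is nilpotent of bounded exponent. So Proposition 3.1 and Hochschild–Serre give surjections
$$\mathcal P_m[[\Delta]]\to T_m^\xi/I_m^\xi,$$
with $I_m^\xi$ nilpotent of exponent independent of $m$. In the target, $J\mathfrak o=0$ and (2.2) holds. Moreover, the $n$ generators of $\Delta$ belonging to $v\in Q_m$ are the roots of the characteristic polynomial of an element of $I_{F_v}$.

*Step 2: a free group.* Let $\Gamma_m$ be the largest quotient of $G_{F,S\cup Q_m}$ in which $\ker\bar x$ has pro-$l$ image. All our liftings and determinants factor through $\Gamma_m$ [Ch, Lemma 3.8]. By class field theory, the $\Gamma_m$ have a bounded number of topological generators. By Gaschütz's lemma, there are a free group $\Phi$ of finite rank $s$ and maps $\Phi\to\Gamma_m$ with dense image, all lifting one map $\Phi\to\Gamma_0$.

Let $\mathcal P$ be the pseudodeformation ring of $\Phi$ over $\widetilde\Lambda$. Let $\mathcal R$ be the $\mathcal G$-valued lifting ring of $\Phi$ over $\widetilde\Lambda$, with the variables $Z$ adjoined. Write
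$$\mathcal P_m=\mathcal P/\mathfrak b_m,\qquad (\mathcal R_m\widehat\otimes\widetilde\Lambda)[[Z]]=\mathcal R/\mathfrak c_m .$$
Then $\mathfrak b_m\mathcal R\subset\mathfrak c_m$.

The universal lifting spans $\mathfrak I(\mathcal R)$. The trace form on $\mathfrak I$ has determinant $\pm y^{2n_1n_2}$, and its kernel over any ring is killed by $y$. Consequently
$$y^{2n_1n_2}\in J\mathcal R,\qquad y\,\mathfrak c_m\subset\mathfrak b_m\mathcal R.\tag{4.2}$$
For the second inclusion, note that if $\gamma\in\widehat\Phi$ is trivial in $\Gamma_m$, then $x(\gamma)-1$ lies in the kernel of the trace form modulo $\mathfrak b_m$.

Over the absolutely irreducible locus, $\mathrm{GL}_n^s$ is a $\mathrm{PGL}_n$-torsor over the finite type scheme of determinants of $\Phi$ [Ch, Corollary 2.23]. Also $\mathcal G^s[1/y]=\mathrm{GL}_n^s\times\mathbb G_m$. The rings $\mathcal P$ and $\mathcal R$ arise from these schemes by completing and adjoining variables. Together with (4.2), this gives:

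**(F)** The map $\mathcal P\to\mathcal R[1/y]$ is flat. At closed points of characteristic zero, it is formally smooth of relative dimension $n^2(|S|+1)$.

*Step 3: patching.* Fix a non-principal ultrafilter. We take limits along it of ideals, homomorphisms and matrices, working modulo each power of the maximal ideal, where there are only finitely many possibilities. This yields the following.

- Bounded complexes $C^\xi_\infty$ of finite free $S_\infty$-modules, with $C_\infty^1/\varpi\cong C_\infty^{\xi_0}/\varpi$ and $C^1_\infty\otimes_{S_\infty}\Lambda\cong C$.
- Finite commutative $S_\infty$-algebras $T^\xi$, the images of $\prod_mT_m^\xi$ in the endomorphisms of $C_\infty^\xi$ up to homotopy.
- Nilpotent ideals $I^\xi\subset T^\xi$ and surjections $\mathcal P[[\Delta]]\to T^\xi/I^\xi$.
- A surjection $\mathcal B\to\mathcal R/\mathfrak c_\infty$, by Proposition 2.3.

By Chebotarev's theorem, the maps from $\mathcal P$ are compatible with both isomorphisms of complexes, modulo nilpotent ideals.

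The generators of $\Delta$ are roots of monic polynomials over $\mathcal P$ that become $(X-1)^n$ over $\mathcal P_0$. So $T^\xi/I^\xi$ is finite over $\mathcal P$. Moreover, a point of $\operatorname{Spec}\mathcal P_0$ has at most one preimage in $\operatorname{Spec}T^1$, and $\Delta$ is trivial at that preimage. The liftings $x$ and $z$, with $Z=0$, define points of $\operatorname{Spec}\mathcal R/\mathfrak c_\infty$ lying over $\operatorname{Spec}\mathcal P_0$.

Let $\mathfrak a^\xi=\ker(\mathcal P\to T^\xi/I^\xi)$. At finite level, $J\mathfrak o=0$ implies the identities (2.1) after multiplication by $y^{2n_1n_2+1}$. This exponent does not depend on $m$. Using (4.2), we conclude:

**(Q)** The ring $\mathcal R[1/y]/\mathfrak a^\xi$ is a quotient of $\mathcal A^\xi$.

For a finite $T^\xi$-module $M$, put
$$M^\sharp=\bigoplus_j\big((I^\xi)^jM/(I^\xi)^{j+1}M\big)\otimes_{\mathcal P}\mathcal R[1/y].$$
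This is a finite $\mathcal A^\xi$-module. By flatness, its length at a prime is additive in $M$. For a main component $\eta$ of $\mathcal A^\xi$, define
$$\mu^\xi(\eta)=\sum_i(-1)^i\operatorname{length}H^i(C^\xi_\infty)^\sharp_\eta.$$

We will use [CG, Lemma 6.2] in the following form. Suppose that a nonzero perfect complex over a regular local ring has its closed fibre concentrated in an interval of length $k$. Then its support has codimension at most $k$. If equality holds, the complex has only one nonzero cohomology group.

*Step 4: one main component has $\mu^1\ne0$.* The representation $\Pi$ defines a prime $\mathfrak q$ of $T^1$, which has the same image in $\operatorname{Spec}\mathcal P$ as $z$. Complete $C^1_\infty$ at $\mathfrak q\cap S_\infty$ and take the direct summand belonging to $\mathfrak q$. By Lemma 3.2(1), its closed fibre lies in an interval of length $l_0$.

By (F), (Q), Proposition 2.6 and (4.1), every component of $\operatorname{Spec}T^1$ through $\mathfrak q$ has dimension at most $\dim S_\infty-l_0$. Hence one of them has exactly this dimension, and $H^*(C_\infty^1)_{\mathfrak q}$ is concentrated in a single degree. By (F), the inverse image of that component contains a main component $\eta$ through $z$. Since $\mathfrak q$ is the only prime above the image of $z$, we have $\mu^1(\eta)\neq0$.

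*Step 5: every main component has $\mu^1\ne0$.* Let $\eta$ be any main component of $\mathcal A^1$, and take $\bar\eta$ as in Proposition 2.6. For a finite module $N$ over $\mathcal A^1_{\bar\eta}$,
$$\operatorname{length}N/\varpi-\operatorname{length}N[\varpi]=\operatorname{length}\big(\mathcal A^1_{\bar\eta}/(\eta,\varpi)\big)\cdot\operatorname{length}N_\eta .$$
It follows that the alternating sum of the lengths of $H^i(C^1_\infty/\varpi)^\sharp_{\bar\eta}$ is a positive multiple of $\mu^1(\eta)$. Because $C_\infty^1/\varpi\cong C_\infty^{\xi_0}/\varpi$, the same number is a positive multiple of $\mu^{\xi_0}(\eta_0)$. So $\mu^1(\eta)\neq0$ if and only if $\mu^{\xi_0}(\eta_0)\neq0$. The latter condition does not depend on $\eta$, and it holds by Step 4.

*Step 6: conclusion.* By Proposition 2.8, $x$ lies in the closure of a main component $\eta$. By Step 5, $\eta$ is a minimal prime of $\mathcal R[1/y]/\mathfrak a^1$. By (F) and (4.1), it lies over the image of a component $Y$ of $\operatorname{Spec}T^1$ with
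$$\dim Y=\dim S_\infty-l_0.$$
The image of $Y$ in $\operatorname{Spec}\mathcal P$ is closed, so $Y$ contains a prime $\mathfrak q$ above the image of $x$. This prime has weight $\lambda$, and $\Delta$ is trivial at it.

Let $C'$ be the summand belonging to $\mathfrak q$ of the completion of $C_\infty^1$. It is a nonzero perfect complex over the completion $S'$ of $S_\infty$ at $\mathfrak q\cap S_\infty$. Its closed fibre is dual to a summand of the generalized $\rho_x^{\rm ss}$-eigenspace of $H^*(X_K,\mathcal V_\lambda)[1/l]$. Suppose that this eigenspace lies in an interval of length $k$. Then $C'$ is represented by a complex of free modules of length $k$.

The component $Y$ gives a minimal prime $\mathfrak y$ of $\widehat T^1_{\mathfrak q}$ whose contraction to $S'$ has height $l_0$. Complete $C'$ at this contraction and take the summand belonging to $\mathfrak y$. We obtain a nonzero perfect complex of length at most $k$, with cohomology of finite length, over a regular local ring of dimension $l_0$. Hence $k\ge l_0$. ∎

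## 5 Potential automorphy

In this section we construct the lifting $z$ required by Theorem 4.1.

**Proposition 5.1.** *Let $F$ be imaginary and $l\ge2n+2$. Let $(\bar r_1,\bar r_2)$ be enormous and $\bar x$ non-split. Then there is a CM Galois extension $L/\mathbb Q$, linearly disjoint from any given number field, such that condition 2 of Theorem 4.1 holds over $FL$, with $y=l$.*

*Proof.* We apply the proof of [Qi, Theorem 1.1] to $\bar\rho$. That proof constructs the following objects.

- A field $F_1=FL_1$, with $L_1/\mathbb Q$ a CM Galois extension having the required disjointness.
- The ring of integers $W$ of a finite unramified extension of $\mathbb Q_l$, with residue field $k\supset\mathbb F$, and a character $\bar\psi:G_{F_1}\to k^\times$.
- A smooth geometrically connected curve $Y/F_1$ with a lisse $W$-sheaf $\mathcal W$ of rank $n$. The curve is the cover of the base of the Dwork family given by a level structure at an auxiliary prime.

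These objects have two properties.

**(D1)** The geometric monodromy group of $\mathcal W/l$ is $\mathrm{SL}_n(k)$, and $\det(\mathcal W/l)=\det(\bar\rho\otimes\bar\psi)$.

**(D2)** For any geometrically connected finite étale cover $Y'\to Y$, there are $L\supset L_1$ as in the statement and $t\in Y'(FL)$ such that $\mathcal W_t[1/l]$ is ordinary above $l$ and its semisimplification is attached to a cohomological cuspidal representation.

In [Qi], (D2) is proved for the cover that classifies isomorphisms with $\bar\rho\otimes\bar\psi$ of fixed determinant. The argument uses only that this cover is finite étale and geometrically connected. Indeed, Moret-Bailly's theorem is applied to $\mathrm{Res}_{F_1/\mathbb Q}Y'$, which has real points because $F_1$ is totally complex. The conditions at finite primes $p$ are pulled back from open sets of $\overline{\mathbb Q}_p$-points of the base. Finally, ordinarity and automorphy depend only on the image of $t$ in $Y$.

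We choose a different cover. By (D1), the closed commutator subgroup of the geometric monodromy group of $\mathcal W$ surjects onto $\mathrm{SL}_n(k)$. Since $l\ge5$, the $l$-th power of a lift of a transvection $1+X$ is $1+lX$ modulo $l^2$. These $X$ generate $\mathfrak{sl}_n(k)$ additively. So the geometric monodromy group modulo $l^2$ contains $\mathrm{SL}_n(W/l^2)$.

Put $y=l$, so that $\mathcal G(W)\subset\mathrm{GL}_n(W)$. Let $\mathcal G^1=\ker(\mathcal G(W)\to\mathcal G(k))$. This group contains $1+l^2\mathrm M_n(W)$, and $\det\mathcal G^1=1+lW$. The bases of $\mathcal W$ modulo $\mathcal G^1$ form a finite étale cover of $Y$ on which $\mathcal G(k)$ acts. Twist this cover by $\bar x\otimes\bar\psi$.

The geometric components of the twisted cover correspond to the isomorphisms $\det(\bar\rho\otimes\bar\psi)\cong\det(\mathcal W/l)$. By (D1), each of them is defined over $F_1$. Let $Y'$ be one of them and apply (D2).

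By construction, $\mathcal W_t$ has a basis in which $G_{FL}$ acts through $\mathcal G(W)$ and lifts $\bar x\otimes\bar\psi$. Twisting by the inverse of the Teichmüller lift of $\bar\psi$ gives an admissible lifting $z$. Since $\rho_z$ is irreducible, it equals $r_\iota(\Pi)$ for a cuspidal $\Pi$. By [AHTW1, Theorem 1.2.1], $r_\iota(\Pi)$ has the expected Hodge–Tate weights and satisfies semisimplified local-global compatibility at $l$. So $\Pi$ is $\iota$-ordinary by [Ma, Lemma 5.18]. ∎

*Proof of Theorem 1.4.* We may assume that $F$ is imaginary. By [BC, Theorem 1.4.4], the order generated by the image of $r$ is a generalized matrix algebra. Since $r$ is irreducible, this order is conjugate to $\mathfrak I(\mathcal O)$ for some nonzero $y\in\varpi\mathcal O$.

Thus $r=\rho_x$ for an admissible $x$. The image of $\bar x$ spans $\mathfrak I(\mathbb F)$, so $\bar x$ is non-split. Now apply Proposition 5.1, Theorem 4.1 and Lemma 3.2(1). ∎

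## 6 Applications

### 6.1 Applications to Selmer groups

**Theorem 6.1.** *Let $r_1,r_2$ be algebraic representations of $G_F$ with different motivic weights. Suppose that $l\ge2n+2$, that $r_1\oplus r_2$ is ordinary above $l$, and that condition 2 of Theorem 1.1 holds. Then at least one of $H^1_f(F,r_1\otimes r_2^\vee)$ and $H^1_f(F,r_2\otimes r_1^\vee)$ is zero.*

*Proof.* Restriction to a finite extension is injective on $H^1_f$, so we may assume that $F$ is imaginary. Suppose that both groups are nonzero.

Choose lattices in $r_1$ and $r_2$. In each Selmer group, choose a nonzero class represented by an integral class not divisible by $\varpi$. Its reduction modulo $\varpi$ is then nonzero. The two cocycles define an admissible $x:G_F\to\mathcal G(\mathcal O)$ with $y=0$ and non-split reduction.

By Proposition 5.1 and Theorem 4.1, after a base change the eigensystem of $r_1\oplus r_2$ occurs in two degrees at least $l_0$ apart. Our base changes keep the $r_i$ irreducible and keep $r_1\not\cong r_2\otimes\varepsilon^{\pm1}$, since both properties hold residually. This contradicts Lemma 3.2(2). ∎

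*Proof of Theorem 1.1.* We may assume that $F$ is imaginary, by adjoining an imaginary quadratic field in which $l$ splits. For any algebraic representation $V'$, Poitou–Tate duality gives [FPR, II.2.2]
$$h^1_f(V')-h^1_f(V'^\vee(1))=h^0(V')-h^0(V'^\vee(1))+\#\{(\tau,h):h\in\mathrm{HT}_\tau(V'),\ h<0\}-d\dim V',\tag{6.1}$$
where weights are counted with multiplicity.

The weights of $V$ are nonzero. They fall into $d\dim V$ pairs $\{(\tau,h),(\tau c,w-h)\}$. Since $w>0$, each pair contains a positive weight. Let $e$ be the number of pairs in which both weights are positive. The $h^0$ terms vanish for $V$ and $V^\vee$, so (6.1) gives
$$h^1_f(V^\vee)\ge e,\qquad h^1_f(V^\vee(1))=e+h^1_f(V).\tag{6.2}$$
In case (a) we have $e>0$, and Theorem 6.1 gives $H^1_f(F,V)=0$.

Now suppose that (b) holds. Let $p$ be a fully decomposed generic prime. Choose a real quadratic field $M^+$ in which $l$ and $p$ split, and which is ramified at a new prime. Choose a quadratic character $\bar\theta$ of $G_{M^+}$ that is trivial at the places above $p$, and is ramified at exactly one of the two places above a second new prime. The induction of $\bar\theta$ has image the dihedral group $D_4$ of order $8$. Its splitting field is linearly disjoint from the Galois closure of that of $\bar\rho\oplus\bar\varepsilon$.

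Put $k_\tau=k$ and $k_{\tau c}=-k$. For the other embeddings $\tau'$, choose $k_{\tau'}=-k_{\tau'c}$ of very large absolute value. There is an algebraic character $\theta$ of $G_{FM^+}$, of motivic weight $0$, whose weights above each $\tau'$ are $0$ and $k_{\tau'}$. After a twist of finite order, we may assume that it lifts $\bar\theta$.

Put $\sigma=\mathrm{Ind}\,\theta$ and $r_i'=r_i\otimes\sigma$. We check the hypotheses of Theorem 6.1 for these representations, whose total dimension is $2n$.

- The weights of $r_1'\oplus r_2'$ are distinct, by the choice of the $k_{\tau'}$. At $v\mid l$ we have $F_v=\mathbb Q_l$, and this representation is a sum of two ordinary ones. So it is ordinary.
- The prime $p$ remains fully decomposed generic.
- Let $h\in H$ be such that $h^2$ has distinct eigenvalues, and let $s\in D_4$ be non-central. Then $h\otimes s$ has distinct eigenvalues, so $\mathbb F[h\otimes s]=\mathbb F[h]\otimes\mathbb F[s]$. The algebras $\mathbb F[s]$ span $\mathrm M_2(\mathbb F)$, which gives Definition 2.1(i).
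- Conditions (ii) and (iii) follow by restricting to $\ker\bar\sigma$.

The representation $V\otimes\operatorname{ad}\sigma$ has motivic weight $w$, and it has the Hodge–Tate weight $h+k$. The argument for case (a) therefore gives $H^1_f(F,V\otimes\operatorname{ad}\sigma)=0$. Since $V$ is a direct summand of $V\otimes\operatorname{ad}\sigma$, we are done. ∎

*Proof of Theorem 1.3.* (1) Since $w>0$, the Euler product for $L(V^\vee(1),s)$ converges absolutely at $s=0$. So its order there is $0$, which equals $h^1_f(V)$ by Theorem 1.1.

By the functional equation, $\operatorname{ord}_{s=0}L(V,s)$ is the order of the pole at $0$ of $\prod\Gamma_{\mathbb C}(s-\min(h,w-h))$. The product is over the pairs considered above, so this order is $e$. By (6.2), $e=h^1_f(V^\vee(1))$.

(2) The kernel of
$$H^2(G_{F,S},V^\vee(1))\to\bigoplus_{v\in S}H^0(F_v,V)^\vee$$
is dual to a subspace of $H^1_f(F,V)$, so it is zero. For $v\mid l$, we have $H^0(F_v,V)=0$ because the weights are positive.

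Let $v\nmid l$. By semisimplified local-global compatibility and the classification of generic unitary representations (see [Ma, §2]), the Frobenius eigenvalues on $V$ have absolute value greater than $q_v^{(w-n)/2}$. The largest weight $h$ of $V$ at any $\tau$ is at least $n-1$, and $w-h\ge1$. So $w\ge n$, and again $H^0(F_v,V)=0$. ∎

### 6.2 Examples

**Example 6.2.** Let $l\ge4n+2$, $\zeta_l\notin F$ and $n_1\ge3$. Suppose that the $\bar r_i$ are defined over $\mathbb F_l$ and that the image of $\bar\rho$ contains $\mathrm{SL}_{n_1}(\mathbb F_l)\times\mathrm{SL}_{n_2}(\mathbb F_l)$. Then the pair is strongly enormous.

Indeed, the conjugates of one diagonal element whose square has distinct eigenvalues give (i). The modules $\mathfrak n^+$ and $\mathfrak n^-$ are absolutely irreducible for $H$, are non-isomorphic, and do not occur in $\mathfrak l$. This gives (ii) and (iii).

**Corollary 6.3.** *Let $A,A'$ be elliptic curves over a CM field $F$, without complex multiplication and not geometrically isogenous. Let $a\geq1$ be odd, $b\ge0$ and $j\ge a+b+2$. For all but finitely many primes $l$ above which both curves have good ordinary reduction,*
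$$H^2\big(G_{F,S},\ \mathrm{Sym}^aH^1(A_{\overline F},\mathbb Q_l)\otimes\mathrm{Sym}^bH^1(A'_{\overline F},\mathbb Q_l)(j)\big)=0,$$
*where $S$ is any finite set containing the $l$-adic places and the places of bad reduction.*

*Proof.* Put $k=j-a-b-1\ge1$, $r_1=\mathrm{Sym}^aH^1(A)(-k)$ and $r_2=\mathrm{Sym}^bH^1(A')^\vee$. All weights of $V$ are positive, $w=a+b+2k\ge3$, and $V^\vee(1)$ is the representation in the statement.

By Serre's open image theorem, for large $l$ the group $H$ is the image of $\mathrm{SL}_2(\mathbb F_l)^2$. Since $a$ is odd, $H$ contains a diagonal element with distinct eigenvalues. The module $\operatorname{ad}\mathrm{Sym}^a$ is multiplicity free and each of its summands meets the diagonal; the same holds for $b$. This gives (i).

The $H$-module $\mathfrak n^+$ is absolutely irreducible and does not occur in $\mathfrak l$, and $\mathfrak n^-=\mathfrak n^+(w)$. So (ii) and (iii) hold for large $l$.

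At a fixed good prime $p$ that splits completely in $F$, the ratios of Frobenius eigenvalues have absolute value $1$ or $p^{\pm w/2}$. None of them equals $p$, so $p$ is fully decomposed generic for almost all $l$.

Thus Theorem 1.1 applies. The Frobenius eigenvalues on $V$ at $v\nmid l$ have absolute value at least $q_v^k$, and we conclude as in the proof of Theorem 1.3(2). ∎

## References

[A'C] L. A'Campo, *Rigidity of automorphic Galois representations over CM fields*, IMRN (2024), 4541–4623.

[ACC+] P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor, J. Thorne, *Potential automorphy over CM fields*, Ann. of Math. 197 (2023), 897–1113.

[AHTW1] L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, *Local-global compatibility of automorphic Galois representations over CM fields at $p$*, arXiv:2607.11763.

[AHTW2] L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, *Adjoint Bloch–Kato Selmer groups of regular algebraic automorphic Galois representations*, arXiv:2607.11769.

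[ANT] P. Allen, J. Newton, J. Thorne, *Automorphy lifting for residually reducible $l$-adic Galois representations, II*, Compos. Math. 156 (2020).

[BC] J. Bellaïche, G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque 324 (2009).

[BK] S. Bloch, K. Kato, *$L$-functions and Tamagawa numbers of motives*, The Grothendieck Festschrift I, 1990.

[BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.

[CG] F. Calegari, D. Geraghty, *Modularity lifting beyond the Taylor–Wiles method*, Invent. Math. 211 (2018).

[Ch] G. Chenevier, *The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings*, Automorphic Forms and Galois Representations 1, 2014.

[CS] A. Caraiani, P. Scholze, *On the generic part of the cohomology of non-compact unitary Shimura varieties*, Ann. of Math. 199 (2024).

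[FPR] J.-M. Fontaine, B. Perrin-Riou, *Autour des conjectures de Bloch et Kato*, Proc. Sympos. Pure Math. 55, Part 1, 1994.

[Fr] J. Franke, *Harmonic analysis in weighted $L_2$-spaces*, Ann. Sci. ENS 31 (1998).

[FS] J. Franke, J. Schwermer, *A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups*, Math. Ann. 311 (1998).

[Gu] R. Guralnick, *Small representations are completely reducible*, J. Algebra 220 (1999).

[Ha] M. Harris, *Potential automorphy of odd-dimensional symmetric powers of elliptic curves and applications*, Progr. Math. 270, 2009.

[He] B. Hevesi, *Local-global compatibility at $p\neq\ell$ for torsion automorphic forms*, arXiv:2606.31698.

[Ja] U. Jannsen, *On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology*, Galois Groups over $\mathbb Q$, 1989.

[Ka] K. Kato, *$p$-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004).

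[Ko] T. Koshikawa, *On the generic part of the cohomology of local and global Shimura varieties*, arXiv:2106.10602.

[LTXZZ] Y. Liu, Y. Tian, L. Xiao, W. Zhang, X. Zhu, *On the Beilinson–Bloch–Kato conjecture for Rankin–Selberg motives*, Invent. Math. 228 (2022).

[Ma] K. Matsumoto, *On the potential automorphy and the local-global compatibility for the monodromy operators at $p\neq l$ over CM fields*, arXiv:2312.01551.

[MW] C. Mœglin, J.-L. Waldspurger, *Le spectre résiduel de $\mathrm{GL}(n)$*, Ann. Sci. ENS 22 (1989).

[NT] J. Newton, J. Thorne, *Adjoint Selmer groups of automorphic Galois representations of unitary type*, J. Eur. Math. Soc. 25 (2023).

[Qi] L. Qian, *Potential automorphy for $\mathrm{GL}_n$*, Invent. Math. 231 (2023); arXiv:2104.09761.

[Sc] P. Scholze, *On torsion in the cohomology of locally symmetric varieties*, Ann. of Math. 182 (2015).

[So] C. Soulé, *$K$-théorie des anneaux d'entiers de corps de nombres et cohomologie étale*, Invent. Math. 55 (1979).

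[SW] C. Skinner, A. Wiles, *Residually reducible representations and modular forms*, Publ. Math. IHÉS 89 (1999).

[Ta] R. Taylor, *Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. II*, Publ. Math. IHÉS 108 (2008).
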